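\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\la{\lambda}
\def\ve{\varepsilon}
\def\ka{\kappa}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}
\title[Gel'fand problem on an annulus]{The complete bifurcation diagram of the Gel'fand problem on an annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all solutions of
\[
\Delta w+\la|x|^{2\alpha}e^{w}=0\quad\text{in }\Omega,\qquad w=0\quad\text{on }\partial\Omega,
\]
for every planar annulus $\Omega$, every $\alpha\in\R$ and every $\la>0$, with no assumption on mass, symmetry or Morse index. Up to rotations, the non-radial solutions form exactly one curve for each $k\ge1$. This curve is a graph over an explicit interval $(0,\la_k)$ and joins a radial solution to a regular $k$-gon of bubbles. Its points are non-degenerate modulo rotations and have Morse index $2k-1$. We also show that the $m$-vortex Hamiltonian of an annulus has only one critical point up to symmetries, and we find all solutions in a disc with a singular source at its centre.
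\end{abstract}
\maketitle

\section{\bf Introduction}
The subject of this paper is the Gel'fand problem
\begin{equation}\label{G}
\begin{cases}
-\Delta w=\la he^{w}\quad&\text{in }\Omega,\\
w=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^2$ is a smooth bounded domain, $h$ is a positive weight and $\la>0$. The number $\la\int_\Omega he^w$ is called the \emph{mass} of $w$. One would like to know how many solutions there are for each $\la$, and whether the linearized problem
\begin{equation}\label{lin}
\Delta\phi+\la he^w\phi=0\quad\text{in }\Omega,\qquad\phi=0\quad\text{on }\partial\Omega
\end{equation}
has non-trivial solutions. There is a general theory for masses up to $8\pi$, see \cite{Su,BL,BJ}. Most of what is known about larger masses concerns the limit $\la\to0$.

\medskip
\noindent{\bf Definition 1.1.} \emph{Solutions $w_n$ of \eqref{G} with $\la=\la^{(n)}\to0$ form an $m$-bubbling sequence if $\la^{(n)}he^{w_n}\rightharpoonup8\pi\sum_{j=1}^m\delta_{q_j}$ as measures on $\overline\Omega$, for some distinct points $q_1,\dots,q_m\in\Omega$.}
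\medskip

Let $G$ be the Dirichlet Green function and $R(x,x')=G(x,x')+\frac1{2\pi}\log|x-x'|$. Suppose that $h$ is smooth and positive on $\overline\Omega$, that $\la^{(n)}\to0$, and that the masses have a finite positive limit. By \cite{NS1,MW}, a subsequence is then $m$-bubbling for some $m$, and $(q_1,\dots,q_m)$ is a critical point of the $m$-vortex Hamiltonian
\[
f_m(x_1,\dots,x_m)=\sum_{j=1}^m\big[\log h(x_j)+4\pi R(x_j,x_j)\big]+4\pi\sum_{l\ne j}G(x_l,x_j).
\]
Our starting point is the local uniqueness theorem of Bartolucci, Jevnikar, Lee and Yang. The corresponding non-degeneracy result can be found in \cite{GOS}.

\begin{Thm}[\cite{BJLY}]\label{thA}
Two $m$-bubbling sequences which have the same parameters and blow up at the same non-degenerate critical point of $f_m$ coincide for large $n$.
\end{Thm}

To obtain the bifurcation diagram from Theorem \ref{thA}, one would have to find all critical points of all the $f_m$, to follow the resulting branches away from $\la=0$, and to exclude any other solution. This is especially hard if $\Omega$ is multiply connected. Then every $m$ occurs \cite{DKM}, and the mass may also diverge along a curve \cite{KPV}.

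The model case is the annulus with $h\equiv1$, which was studied by Lin \cite{Lin} and by Nagasaki and Suzuki \cite{NS2}. Its radial solutions form a curve with one turning point, and non-radial solutions of every symmetry order bifurcate from the upper part of this curve. Dancer \cite{Da} proved that these bifurcations are global. These results leave open whether the branches turn or bifurcate again, and whether there are other solutions. Even the possible blow up sets were, to our knowledge, unknown. Grossi and Takahashi \cite{GT} showed that two blow up points must be antipodal, and conjectured that $m$ blow up points form a regular polygon. Theorem \ref{thA} does not apply here, since $f_m$ is invariant under rotations.

We answer these questions. From now on
\begin{equation}\label{setting}
\Omega=\{e^{-L}<|x|<1\},\qquad h(x)=|x|^{2\alpha},\qquad L>0,\quad\alpha\in\R,\quad\nu=(1+\alpha)L,
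\end{equation}
and $\theta$ is the polar angle. The radial solutions form a family $w^p$, $p>|1+\alpha|$, with parameter
\begin{equation}\label{lap}
\la(p)=4p^2e^{\nu}\,\frac{\cosh pL-\cosh\nu}{\sinh^2pL}.
\end{equation}
For $k=0,1,2,\dots$ let $p_k$ be the unique root $p>\max\{k,|1+\alpha|\}$ of
\begin{equation}\label{pk}
2p\,(\cosh pL-\cosh\nu)(p\coth pL-k\coth kL)=(p^2-k^2)\sinh pL,
\end{equation}
where $k\coth kL=1/L$ if $k=0$, and put $\la_k=\la(p_k)$. By Lemma \ref{radial} below, $\la_0$ is the maximum of $\la(p)$ and $\la_0>\la_1>\la_2>\dots\to0$.

\begin{theorem}\label{main}
Assume \eqref{setting}. For every integer $k\ge1$ there is a smooth curve $w_{k,\la}$, $0<\la<\la_k$, of solutions of \eqref{G} with the following properties.
\begin{itemize}
\item[(i)] Every non-radial solution of \eqref{G}, for any $\la>0$, is a rotation of exactly one $w_{k,\la}$.
\item[(ii)] The function $w_{k,\la}$ is even and $\frac{2\pi}k$-periodic in $\theta$, and strictly decreasing in $\theta\in(0,\frac\pi k)$. It converges to $w^{p_k}$ as $\la\to\la_k$.
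\item[(iii)] The solutions of \eqref{lin} at $w_{k,\la}$ are the multiples of $\partial_\theta w_{k,\la}$. The Morse index of $w_{k,\la}$ is $2k-1$.
\item[(iv)] The mass of $w_{k,\la}$ is larger than $8\pi k$ and tends to $8\pi k$ as $\la\to0$.
\end{itemize}
Consequently \eqref{G} has no solution if $\la>\la_0$, one solution if $\la=\la_0$, and exactly $k+2$ solutions up to rotations if $\la_{k+1}\le\la<\la_k$, $k\ge0$.
\end{theorem}

\noindent{\bf Remark 1.1.} \emph{The solutions $w_{k,\la}$ are expressed by Weierstrass functions, see \eqref{explicit}. Since $\la_k\sim8k^2e^{\nu-kL}$, the number of solutions up to rotations is $L^{-1}\big(\log\frac1\la+2\log\log\frac1\la\big)+O(1)$ as $\la\to0$. The theorem also lists all solutions of the mean field equation on an annulus. It does not count those of a given mass, because we do not prove that the mass is monotone along the curves.}
\medskip

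The next result proves the conjecture of \cite{GT}. It also gives, on annuli, a form of Theorem \ref{thA} with no hypothesis on the blow up set.

\begin{theorem}\label{vortex}
Assume \eqref{setting} and let $m\ge1$. Up to rotations and permutations, $f_m$ has exactly one critical point, and it is a regular $m$-gon centred at the origin. If $w_n$ is an $m$-bubbling sequence, then $w_n$ is a rotation of $w_{m,\la^{(n)}}$ for all large $n$.
\end{theorem}

The limiting case $L=\infty$ is the unit disc with a singular source at the origin. Its blow up solutions were recently classified by Chen, Li, Li and Wei \cite{CLLW}. Here too we can treat every $\la$.

\begin{theorem}\label{disc}
Let $\Omega$ be the unit disc and $h=|x|^{2\alpha}$, $\alpha>-1$. The number of bounded radial solutions of \eqref{G} is two, one or zero according as $\la$ is smaller than, equal to or larger than $2(1+\alpha)^2$. Up to rotations, the other bounded solutions are in bijection with the integers $k\ge1$ such that $\la<2\big((1+\alpha)^2-k^2\big)$. The $k$-th one has minimal period $\frac{2\pi}k$ in $\theta$.
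\end{theorem}

Let us describe the proof of Theorem \ref{main}. A solution gives a holomorphic potential $Q$ on the strip covering $\Omega$. We study the equation $\psi''=(Q+t)\psi$, where $t$ is a spectral parameter. The Dirichlet condition says that $Q$ and $\overline Q$ are related by a Darboux transformation on each boundary line. The composition of these two transformations is a $2\times2$ matrix $M(t)$, entire in $t$.

This is a form of Sklyanin's construction \cite{Sk} for integrable boundary conditions. Since the work of Hitchin \cite{Hi} and of Pinkall and Sterling \cite{PS}, such structures are known to produce spectral curves of finite genus; see \cite{KS} for the sinh-Gordon equation on annuli. The difficulty is to bound the genus. For embedded minimal annuli in $\mathbb S^2\times\R$ this was done in \cite{HKS} by deforming the spectral curve.

Our main new step is the positivity identity \eqref{key}, which gives the bound directly. It forces $M(t)$ to be scalar at so many points that the genus is at most one, that is, $Q$ is constant or a Lam\'e potential. Linearizing the same argument reduces non-degeneracy to an inequality between elliptic integrals, and the count then follows by continuation. For $L=\infty$ the boundary relation becomes the travelling wave equation of Benjamin--Ono, whose solutions were classified by Amick and Toland \cite{AT}.

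Section 2 collects some preliminary facts. Theorem \ref{main} is proved in Section 3, and Theorems \ref{vortex} and \ref{disc} in Section 4. Three computations are postponed to the Appendix.

\section{Preliminaries}
Write $x=e^{iz}$, $z=\theta+iy$. Functions on $\Omega$ become $2\pi$-periodic functions on the strip $\Sigma=\{y_0<y<y_1\}$, where $y_0=0$ and $y_1=L$. Later we shall translate $z$ by a complex constant, so that only $y_1-y_0=L$ is kept. Let $\Sigma_j=\{y=y_j\}$, $j=0,1$, and let $\langle\cdot\rangle$ be the mean value in $\theta$. In terms of $U=w-2(1+\alpha)y+\log\frac\la8$, problem \eqref{G} reads
\begin{equation}\label{U}
\Delta U+8e^U=0\ \text{ in }\Sigma,\qquad e^U=\ve_j\ \text{ on }\Sigma_j,\qquad\ve_0=\frac\la8,\quad\ve_1=\frac\la8e^{-2\nu}.
\end{equation}
Set
\[
\rho=e^{-U/2},\qquad v=\frac{\rho_z}\rho,\qquad Q=\frac{\rho_{zz}}\rho=v_z+v^2,\qquad\ka_j=\frac14U_y\big|_{\Sigma_j}.
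\]
The equation says that $v_{\bar z}=\rho^{-2}$. Hence $Q$ is holomorphic in $\Sigma$, and it is smooth up to the boundary. On $\Sigma_j$ we have $v=i\ka_j$ and $v_z=v_\theta-v_{\bar z}$, so that
\begin{equation}\label{bc}
Q=i\ka_j'-\ka_j^2-\ve_j\quad\text{on }\Sigma_j,\qquad j=0,1.
\end{equation}
The mass of $w$ is $8\pi(\langle\ka_0\rangle-\langle\ka_1\rangle)$. By uniqueness in the Cauchy problem, $w$ is determined by $\la$ and $\ka_0$. In particular $w$ has every symmetry of $\ka_0$, and $w$ is radial if $\ka_0$ is constant. If $\psi$ is holomorphic and $\psi''=Q\psi$, then differentiation in $z$ shows that
\begin{equation}\label{cons}
\rho\,(\psi'-v\psi)\ \text{ is antiholomorphic},\qquad\rho\,|\psi'-v\psi|^2+\rho^{-1}|\psi|^2\ \text{ is constant}.
\end{equation}

For $\alpha=0$ the next lemma is essentially contained in \cite{Lin,NS2}. A proof is given in the Appendix.

\begin{lemma}\label{radial}
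The radial solutions form a smooth curve $w^p$, $p>|1+\alpha|$, with parameter \eqref{lap} and mass $8\pi p\,(\cosh pL-\cosh\nu)/\sinh pL$. The numbers $p_k$ are well defined and increasing, and $p_k=k+o(1)$. We have $\la'(p)>0$ for $p<p_0$ and $\la'(p)<0$ for $p>p_0$.

The second Dirichlet eigenvalue of $-\partial_y^2-8e^U$ on $(0,L)$ is positive. The first one, $\mu(p)$, satisfies $\mu>0$ for $p<p_0$, $\mu'<0$ for $p>p_0$, and $\mu(p_k)=-k^2$.
\end{lemma}

We shall use some classical facts on the Weierstrass functions $\wp,\zeta,\sigma$, see \cite[Chapters XX and XXIII]{WW}. We allow the degenerate case of vanishing discriminant. First,
\begin{align}
\big(\zeta(z_1)+\zeta(z_2)-\zeta(z_1+z_2)\big)^2&=\wp(z_1)+\wp(z_2)+\wp(z_1+z_2),\label{add1}\\
\zeta(z_1)+\zeta(z_2)+\zeta(a)-\zeta(z_1+z_2+a)&=\frac{\sigma(z_1+z_2)\sigma(z_1+a)\sigma(z_2+a)}{\sigma(z_1)\sigma(z_2)\sigma(a)\sigma(z_1+z_2+a)}.\label{add2}
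\end{align}
Hermite's function
\[
\Phi_a(z)=\frac{\sigma(z+a)}{\sigma(z)\sigma(a)}\,e^{-\zeta(a)z}
\]
solves $\Phi_a''=(2\wp+\wp(a))\Phi_a$. As a function of $a$ it has the periods of $\wp$. Moreover $\Phi_{-a}(z)=-\Phi_a(-z)$, and
\begin{equation}\label{herm}
\Phi_a(z)\Phi_a(-z)=\wp(a)-\wp(z),\qquad\frac{d}{dz}\log\frac{\Phi_a(z)}{\Phi_a(-z)}=\frac{\wp'(a)}{\wp(a)-\wp(z)}.
\end{equation}

Suppose that the invariants $g_2,g_3$ are real and that $2\pi$ is a period. Let $\Gamma$ be the group of periods, which is also the set of poles. Let $2\pi/k$ and $i\tau$ be its first elements on the positive real and imaginary axes. There are three cases. Either $\Gamma=\frac{2\pi}k\Z$ and $\tau=\infty$; or $\Gamma$ is rhombic, generated by $\frac{2\pi}k$ and $\frac\pi k+\frac{i\tau}2$; or $\Gamma$ is rectangular, generated by $\frac{2\pi}k$ and $i\tau$. In each case
\[
P(s)=\wp(is)
\]
is real and even, has period $\tau$ if $\tau<\infty$, tends to $-\infty$ at $0$, and satisfies $P'>0$ on $(0,\tau/2)$.

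In the rectangular case let $\omega_1=\pi/k$, $\omega_3=i\tau/2$, $\omega_2=\omega_1+\omega_3$ and $e_l=\wp(\omega_l)$. We have $\Im\wp<0$ inside the rectangle with vertices $0,\omega_1,\omega_2,\omega_3$, and $e_3\le\wp\le e_2$ on the line $y=\tau/2$. Also,
\begin{equation}\label{half}
\wp(z+\omega_l)-e_l=\frac{A_l}{\wp(z)-e_l},\qquad A_l=\prod_{l'\ne l}(e_l-e_{l'})=\frac12\wp''(\omega_l).
\end{equation}
The mean of $\wp$ has the same value $e_h$ on all horizontal lines which avoid $\Gamma$, and the same value $e_v$ on all such vertical lines. We have
\begin{equation}\label{leg}
e_3<e_h<e_2<e_v<e_1,\qquad\zeta(z+i\tau)=\zeta(z)-i\tau e_v,\qquad\tau(e_v-e_h)=k,
\end{equation}
the last identity being Legendre's relation.

\section{Proof of Theorem \ref{main}}
The proof rests on three lemmas. The first is the classification itself.

\begin{lemma}\label{structure}
Let $w$ be a non-radial solution. There are a rectangular lattice $\Gamma=\frac{2\pi}k\Z+i\tau\Z$, with $k\ge1$ an integer, and numbers $\beta,b_0,b_1$ with
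\begin{equation}\label{range}
0<\beta<b_j<\tau-\beta,\qquad b_0+b_1=2L<\tau,
\end{equation}
such that, after a translation of $z$, we have $2y_0=\tau-b_0$, $2y_1=\tau+b_1$ and
\begin{gather}
Q=2\wp+C,\qquad C=P(\beta),\qquad\ve_j=P(b_j)-C,\label{data}\\
e^{-U/2}=c_+|\Phi_{i\beta}(z)|^2+c_-|\Phi_{i\beta}(-z)|^2,\qquad c_\pm>0.\label{explicit}
\end{gather}
In this coordinate $w$ is even in $\theta$, its minimal period is $2\pi/k$, and $\ka_0'<0$ on $(0,\pi/k)$.
\end{lemma}

\begin{lemma}\label{nondeg}
If $w$ is a non-radial solution, then every solution of \eqref{lin} is a multiple of $\partial_\theta w$.
\end{lemma}

\begin{lemma}\label{bounds}
Fix $k\ge1$. The solutions of minimal period $2\pi/k$ satisfy $\la\le c$ and $0<w\le2\log\frac1\la+c$ in $\Omega$, with $c=c(k,L,\alpha)$. Their masses are larger than $8\pi k$ and tend to $8\pi k$ as $\la\to0$.
\end{lemma}

We first show how the theorem follows from these lemmas.

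\begin{proof}[Proof of Theorem \ref{main}]
Fix $k$. Let $\mathcal X$ be the space of functions in $C^{2,1/2}(\overline\Omega)$ which vanish on $\partial\Omega$ and are even and $\frac{2\pi}k$-periodic in $\theta$. Let $\mathcal S$ be the set of solutions $(\la,w)\in(0,\infty)\times\mathcal X$ with $\langle\ka_0\cos k\theta\rangle>0$. By Lemma \ref{structure}, the elements of $\mathcal S$ have minimal period $2\pi/k$ and satisfy $\ka_0'<0$ on $(0,\pi/k)$. Conversely, each solution of minimal period $2\pi/k$ has exactly one rotation in $\mathcal S$.

Since $\partial_\theta w$ is odd, Lemma \ref{nondeg} allows us to use the implicit function theorem in $\mathcal X$. Thus each component of $\mathcal S$ is a smooth graph over an open interval of values of $\la$.

Let $(\bar\la,\bar w)\notin\mathcal S$, with $\bar\la>0$, be a limit of points $(\la^{(n)},w_n)$ of $\mathcal S$. The function $\ka_0$ of $\bar w$ is non-increasing on $(0,\pi/k)$ and orthogonal to $\cos k\theta$. So it is constant, and $\bar w=w^p$ for some $p$. A subsequence of $\partial_\theta w_n/\|\partial_\theta w_n\|_\infty$ converges in $C^1(\overline\Omega)$ to a non-trivial odd $\frac{2\pi}k$-periodic solution of \eqref{lin} at $w^p$. By Lemma \ref{radial} the limit is $\varphi(y)\sin lk\theta$, where $\varphi$ is a first eigenfunction and $\mu(p)=-l^2k^2$. Its normal derivative on $\Sigma_0$ does not change sign in $(0,\pi/k)$, so $l=1$. Therefore $(\bar\la,\bar w)=(\la_k,w^{p_k})$.

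At this point the kernel of \eqref{lin} in $\mathcal X$ is spanned by $\varphi(y)\cos k\theta$, and $\mu'(p_k)\ne0$, $\la'(p_k)\ne0$. By the Crandall--Rabinowitz theorem \cite{CR}, $\mathcal S$ is a single arc near $(\la_k,w^{p_k})$. In particular $\mathcal S$ is not empty.

By Lemma \ref{bounds} and elliptic estimates, the interval of a component is bounded, and the component has a limit point outside $\mathcal S$ at each positive endpoint. Hence every component is a graph over $(0,\la_k)$ which ends at $(\la_k,w^{p_k})$. So there is exactly one component, which we call $w_{k,\la}$. Together with Lemmas \ref{radial} and \ref{bounds}, this proves (i), (iv) and the count.

On the sector $0<\theta<\pi/k$, the function $\partial_\theta w_{k,\la}$ is a Dirichlet eigenfunction of the linearized operator with eigenvalue $0$. At $w^{p_k}$ the first eigenvalue of the sector is $0$. The first eigenvalue is always simple, so by continuity it equals $0$ along the whole curve. Hence $\partial_\theta w_{k,\la}$ has one sign in the sector, and (ii) follows.

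The nullity is constant along the curve, and therefore so is the Morse index. At $w^{p_k}$ there are $2k-1$ negative eigenvalues and a double zero eigenvalue. Along the curve the latter splits into $0$ and a small eigenvalue whose eigenfunction lies in $\mathcal X$. We find its sign from the Leray--Schauder degree in a small ball of $\mathcal X$ around $w^{p_k}$.

For $\la$ slightly above $\la_k$, the ball contains only the radial solution, which has index $1$ in $\mathcal X$. For $\la$ slightly below $\la_k$, the radial solution has index $2$. There are then two more solutions, namely $w_{k,\la}$ and its rotation by $\pi/k$, both of index $\iota\in\{1,2\}$ in $\mathcal X$. From $-1=1+2(-1)^\iota$ we get $\iota=1$. So the small eigenvalue is positive, which proves (iii).
\end{proof}

Lemma \ref{bounds} is proved in the Appendix. The rest of this section is devoted to Lemmas \ref{structure} and \ref{nondeg}.

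\subsection{The boundary monodromy}
In this subsection $Q$ is any $2\pi$-periodic holomorphic function on $\Sigma$ which is smooth up to the boundary and satisfies \eqref{bc}, with real $2\pi$-periodic functions $\ka_j$ and real constants $\ve_j$.

For $t\in\C$ let $V_t$ be the two-dimensional space of holomorphic solutions of $\psi''=(Q+t)\psi$. Let $T$ be the translation by $2\pi$ on $V_t$, so that $\det T=1$. If $\psi\in V_t$ and $\chi=\psi'-i\ka_j\psi$ on $\Sigma_j$, then \eqref{bc} gives
\begin{equation}\label{darboux}
\chi'+i\ka_j\chi=(t-\ve_j)\psi,\qquad\chi''=(\overline Q+t)\chi\qquad\text{on }\Sigma_j.
\end{equation}
So there is a conjugate-linear map $J_j:V_t\to V_{\bar t}$ such that $J_j\psi=\overline\chi$ on $\Sigma_j$. It commutes with $T$, and $J_j^2=t-\ve_j$ on $V_t$. We define the linear map
\[
M(t)=J_1J_0:V_t\to V_t.
\]

Let $M(\theta,t)$ be its matrix in terms of the Cauchy data $(\psi,\psi')$ at $\theta+iy_0$. Let $W$ be the matrix which transports Cauchy data from $\theta+iy_0$ to $\theta+iy_1$, and write $F^\sharp(t)=\overline{F(\bar t)}$. Then
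\[
M=W^{-1}B_1^\sharp W^\sharp B_0,\qquad B_j=\begin{pmatrix}-i\ka_j&1\\t-\ve_j-\ka_j^2&-i\ka_j\end{pmatrix}.
\]
Thus $M$ is periodic in $\theta$ and entire in $t$, and $\det M=(t-\ve_0)(t-\ve_1)$.

Put $d(t)=\frac12\operatorname{tr}M$, and let $X(\theta,t)$ be the upper right entry of $M$. Let $|t|\ge1$. In the norm $|\psi|+|t|^{-1/2}|\psi'|$, the matrices $B_j$ are $O(|t|^{1/2})$, and $W^{\pm1}$ are $O(e^{L|\Im\sqrt t|})$ by Gronwall's lemma. Hence
\begin{equation}\label{growth}
|t|^{1/2}|X(\theta,t)|+|d(t)|\le c\,|t|\,e^{2L|\Im\sqrt t|}.
\end{equation}
Since $M(\theta,t)$ represents a fixed map, it satisfies $\partial_\theta M=\big[\big(\begin{smallmatrix}0&1\\Q+t&0\end{smallmatrix}\big),M\big]$. With primes denoting derivatives in $\theta$, this means that
\begin{equation}\label{third}
M-d=\begin{pmatrix}-\frac12X'&X\\(Q+t)X-\frac12X''&\frac12X'\end{pmatrix},\qquad X'''=4(Q+t)X'+2Q'X.
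\end{equation}
So $M(t)$ is scalar if and only if $X(\cdot,t)\equiv0$. Taking determinants we find
\begin{equation}\label{discr}
d(t)^2-(t-\ve_0)(t-\ve_1)=\mathcal I_t(X):=\tfrac14X'^2-\tfrac12XX''+(Q+t)X^2.
\end{equation}

The next lemma is the central point of the paper. It is essential that it holds for \emph{all} $n\ge2$, and not only for large $n$.

\begin{lemma}\label{points}
There are distinct real numbers $t_n>\max\{\ve_0,\ve_1\}$, $n=2,3,\dots$, such that $M(t_n)$ is scalar, $\operatorname{tr}T>2$ on $V_{t_n}$, and $t_n=\big(\frac{\pi n}{2L}\big)^2+O(1)$.
\end{lemma}

\begin{proof}
For real $t\ne\ve_0$, the map $J_0$ is a conjugate-linear automorphism of $V_t$ which commutes with $T$. So $\operatorname{tr}T$ is real for real $t$. For large $t$, the contraction principle gives a periodic solution $g=\sqrt t+O(t^{-1/2})$ of $g'+g^2=Q+t$ on each line $\Sigma_j$. Then $\exp\int g$ is an eigenvector of $T$, and so $\operatorname{tr}T>2$. Let $(t_*,\infty)$ be the maximal interval on which $\operatorname{tr}T>2$.

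For $t>t_*$ choose $\psi\ne0$ with $T\psi=e^{2\pi\gamma}\psi$, where $\gamma=\gamma(t)>0$. Then $J_j\psi$ lies in the same eigenspace, that is,
\begin{equation}\label{cj}
\psi'-i\ka_j\psi=c_j\overline\psi\quad\text{on }\Sigma_j,\qquad|c_j|^2=t-\ve_j,\qquad M\psi=c_0\overline{c_1}\,\psi,
\end{equation}
for some constants $c_j$. In particular $t_*\ge\max\{\ve_0,\ve_1\}$, and $\gamma\to0$ as $t\downarrow t_*$.

The function $\psi^2e^{-2\gamma z}$ is holomorphic and periodic, so it has the same mean $Z$ on $\Sigma_0$ and on $\Sigma_1$. By \eqref{cj}, on $\Sigma_j$ we have $\partial_\theta|\psi|^2=2\Re(\overline{c_j}\psi^2)$. We multiply by $e^{-2\gamma\theta}$ and integrate over a period. The result is
\begin{equation}\label{key}
\Re I_j=\gamma\,\big\langle|\psi|^2e^{-2\gamma\theta}\big\rangle_{\Sigma_j}>0,\qquad\text{where}\quad I_j=\big\langle\overline{c_j}\psi^2e^{-2\gamma\theta}\big\rangle_{\Sigma_j}=\overline{c_j}\,e^{2i\gamma y_j}Z.
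\end{equation}
The numbers $\arg I_j\in(-\frac\pi2,\frac\pi2)$ do not depend on the choice of $\psi$ and are continuous in $t$. So the function
\[
\Theta(t)=2L\gamma+\arg I_0-\arg I_1
\]
is continuous on $(t_*,\infty)$, and $|\Theta-2L\gamma|<\pi$. It follows that for every $n\ge2$ there is $t_n>t_*$ with $\Theta(t_n)=\pi n$.

By \eqref{key}, $c_0\overline{c_1}=\sqrt{\det M}\,e^{-i\Theta}$. Hence the two eigenvalues of $M(t_n)$ are equal. As $M(t_n)$ commutes with $T$, whose eigenvalues are distinct, it is scalar.

Finally, for large $t$ we have $\psi'/\psi=g$ on $\Sigma_j$. Therefore $\gamma=\sqrt t+O(t^{-1/2})$ and $\overline{c_j}\psi^2=|\psi|^2(\sqrt t+O(1))$. The latter gives $\arg I_j=O(t^{-1/2})$. Thus $2L\sqrt{t_n}=\pi n+O(1/n)$.
\end{proof}

With $\tau_n=(\pi n/2L)^2$, consider the entire function
\[
\Pi_0(t)=t\prod_{n\ge2}\frac{t_n-t}{\tau_n}=\frac{\sin2L\sqrt t}{2L\sqrt t}\cdot\frac{\tau_1t}{\tau_1-t}\cdot\prod_{n\ge2}\Big(1+\frac{t_n-\tau_n}{\tau_n-t}\Big).
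\]
On the circles $2L|t|^{1/2}=\pi(N+\frac12)$ we have $\sum_n|\tau_n-t|^{-1}=O(N^{-1}\log N)$. So the last product tends to $1$ as $N\to\infty$, and on these circles
\begin{equation}\label{lower}
|\Pi_0(t)|\ge c\,|t|^{-1/2}e^{2L|\Im\sqrt t|}\qquad\text{for large }N.
\end{equation}

\begin{lemma}\label{lame}
Suppose that $\ve_0,\ve_1\ge0$, that $M(0)$ is scalar and that $\ka_0$ is not constant. Then, after a translation of $z$, we have $Q=2\wp+C$ with $g_2,g_3,C$ real. Moreover $\ka_1$ is not constant, and
\begin{equation}\label{kappa}
i\ka_j=\zeta(2iy_j)-\zeta(z)+\zeta(z-2iy_j)\quad\text{on }\Sigma_j,\qquad\ve_j=P(2y_j)-C.
\end{equation}
There is a non-zero multiple $\Pi$ of $\Pi_0$ such that
\begin{equation}\label{XY}
X=\Pi(t)Y,\qquad Y=t+C-\wp,\qquad\mathcal I_t(Y)=(t+C)^3-\frac{g_2}4(t+C)-\frac{g_3}4.
\end{equation}
\end{lemma}

\begin{proof}
The function $X$ vanishes at $t=0$ and at each $t_n$, so $X/\Pi_0$ is entire in $t$. By \eqref{growth} and \eqref{lower}, it has the form $Y_1(\theta)t+Y_0(\theta)$. It is not identically zero, because $M(t)$ is not scalar when $\Theta(t)\notin\pi\Z$. Comparing powers of $t$ in \eqref{third}, we get
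\[
Y_1'=0,\qquad2Y_0'+Q'Y_1=0,\qquad Y_0'''=4QY_0'+2Q'Y_0.
\]
By \eqref{bc} and periodicity, $Q$ is constant if and only if one of the $\ka_j$ is. So $Q$ and $\ka_1$ are not constant, and this forces $Y_1\ne0$. Let $\Pi=Y_1\Pi_0$. Then $X/\Pi=t-\frac12Q+\frac32C$ for some constant $C$, and $f=\frac12(Q-C)$ satisfies $f'''=12ff'$. This holds on $\Sigma_0$, and hence in $\Sigma$. Integrating twice, we find $f'^2=4f^3-g_2f-g_3$. So $f$ is a translate of $\wp$, and \eqref{XY} follows by substitution.

On $(t_*,\infty)$ the function $d=\sqrt{\det M}\cos\Theta$ is real. By \eqref{discr}, a non-zero multiple of the monic cubic $\mathcal I_t(Y)$ is real there. Hence $C,g_2,g_3$ are real.

We have $2iy_j\notin\Gamma$, since otherwise $\ka_j'=\Im Q=0$ on $\Sigma_j$. Let $\eta$ be the right side of the first formula in \eqref{kappa}. On $\Sigma_j$ we have $z-2iy_j=\bar z$, so $\eta'=\wp(z)-\wp(\bar z)=i\ka_j'$. By \eqref{add1} and \eqref{bc},
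\[
\eta^2=\Re Q-C+P(2y_j)=(i\ka_j)^2-\ve_j-C+P(2y_j).
\]
Thus $\eta-i\ka_j$ and $\eta^2-(i\ka_j)^2$ are both constant. Since $\ka_j$ is not constant, both vanish.
\end{proof}

\subsection{Proof of Lemma \ref{structure}}
Let $\psi\in V_0$. By \eqref{cons}, the conjugate of $\rho(\psi'-v\psi)$ is holomorphic. It agrees with $\ve_j^{-1/2}J_j\psi$ on $\Sigma_j$, and hence everywhere. So $\ve_0^{-1/2}J_0=\ve_1^{-1/2}J_1$ on $V_0$, and $M(0)$ is scalar. Therefore Lemma \ref{lame} applies. The second statement in \eqref{cons} becomes
\begin{equation}\label{rho}
\rho=c\,\big(|\psi|^2+\ve_0^{-1}|J_0\psi|^2\big),\qquad c>0,\quad\text{if }\psi\ne0.
\end{equation}

Put $s_j=2y_j$. Since $P(s_j)-C=\ve_j>0$, there is $\beta\in(0,\tau/2)$ with $C=P(\beta)$. We have $\Phi_a\in V_t$ for $t=\wp(a)-C$. By \eqref{kappa} and \eqref{add2},
\[
\Phi_a'(z)-i\ka_j\Phi_a(z)=-\Phi_a(is_j)\Phi_a(\bar z)\quad\text{on }\Sigma_j.
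\]
Hence
\begin{equation}\label{eig}
J_j\Phi_a=-\overline{\Phi_a(is_j)}\,\Phi_{\bar a},\qquad M\Phi_a=\Phi_a(is_0)\Phi_a(-is_1)\,\Phi_a.
\end{equation}
Taking $\psi=\Phi_{i\beta}$ in \eqref{rho}, we obtain \eqref{explicit}.

As $M(0)$ is scalar, the eigenvalues in \eqref{eig} for $a=\pm i\beta$ are equal. They are non-zero by \eqref{herm}. Thus $\Lambda(s_0)=\Lambda(s_1)$, where
\begin{equation}\label{Lambda}
\Lambda(s)=\log\Big|\frac{\Phi_{i\beta}(is)}{\Phi_{i\beta}(-is)}\Big|,\qquad\Lambda'(s)=-\frac{P'(\beta)}{P(s)-C}.
\end{equation}
The function $\Lambda$ is strictly decreasing on each component of $\{P>C\}$. So $s_0$ and $s_1$ lie in different components, and there is a pole $s_*$ of $P$ between them. The line $y=s_*/2$ is contained in $\Sigma$, where $Q$ has no poles. This is impossible if $\Gamma$ is degenerate or rhombic. So $\Gamma$ is rectangular and $s_*$ is an odd multiple of $\tau$.

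After a translation by a period, $0<y_0<\tau/2<y_1<\tau$. Define $b_0=\tau-s_0$ and $b_1=s_1-\tau$. This gives \eqref{data} and all of \eqref{range} except $2L<\tau$. The function $\ka_0$ is even and $\frac{2\pi}k$-periodic by \eqref{kappa}, and $\ka_0'=2\Im\wp<0$ on $(0,\pi/k)$.

By \eqref{leg}, $\Phi_{i\beta}(z+i\tau)=e^{H(\beta)}\Phi_{i\beta}(z)$, where $H(\beta)=\tau\big(\beta e_v-i\zeta(i\beta)\big)$. Since $H(\tau/2)=0$ and $H'=\tau(e_v-P)>0$, we have $H(\beta)<0$. Now $\Lambda(\tau\pm b)=2H(\beta)\pm\Lambda(b)$, and therefore
\begin{equation}\label{match}
\Lambda(b_0)+\Lambda(b_1)=0,\qquad\Lambda(b_0)-\Lambda(\tau-b_1)=-2H(\beta)>0.
\end{equation}
As $\Lambda$ decreases on $(\beta,\tau-\beta)$, we conclude that $b_0<\tau-b_1$. \qed

\subsection{Proof of Lemma \ref{nondeg}}
We keep the notation of Lemma \ref{structure}. By \eqref{eig} and quasi-periodicity, the eigenvalues of $M(t)$ at $t=\wp(a)-C$ are $E(a)$ and $E(-a)$, where
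\[
E(a)=\Phi_a(ib_0)\Phi_a(ib_1).
\]
So \eqref{discr} and \eqref{XY} give $E(a)+E(-a)=2d(t)$ and $E(a)-E(-a)=\pm\Pi(t)\wp'(a)$, with a fixed sign.

The roots of the cubic $\mathcal I_t(Y)$ are $r_l=e_l-C>0$. They are different from the $t_n$, because $V_{r_l}$ contains the periodic or antiperiodic function $\Phi_{\omega_l}$. Evaluating the first identity and differentiating the second at $a=\omega_l$, we get
\begin{equation}\label{dE}
d(r_l)=E(\omega_l),\qquad\pm A_l\Pi(r_l)=E'(\omega_l)\ne0.
\end{equation}
We need the following inequality, which is proved in the Appendix.

\begin{lemma}\label{signs}
The numbers $S_l=i\,r_l(e_l-e_h)E(\omega_l)/E'(\omega_l)$ are real, and $S_2<\min\{S_1,S_3\}$.
\end{lemma}

Let $\phi$ be a real solution of \eqref{lin}. Then $U+\delta\phi$ solves \eqref{U} modulo $\delta^2$, with the same $\ve_j$. The definition of $M$, the identities \eqref{bc}, \eqref{third} and \eqref{discr}, and the proof that $M(0)$ is scalar use only algebraic operations, differentiation and linear differential equations. So they remain valid modulo $\delta^2$.

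We denote the coefficient of $\delta$ by a dot. Then $\dot X(\cdot,0)=0$, the function $\dot d$ does not depend on $\theta$, and
\begin{equation}\label{dot}
2d\dot d=2\mathcal I_t(X,\dot X)+\dot QX^2,
\end{equation}
where $\mathcal I_t(\cdot,\cdot)$ is the symmetric bilinear form of $\mathcal I_t$. The bound on $W^{\pm1}$ holds uniformly for the potentials $Q+\delta\dot Q$ with $\delta\in\C$, $|\delta|\le1$. By Cauchy's estimate, $\dot X$ and $\dot d$ also satisfy \eqref{growth}.

\medskip
\noindent\emph{Step 1: $\dot d=0$.} The right side of \eqref{dot} vanishes at each $t_n$, and it vanishes to second order at $t=0$. At these points $d^2=\det M\ne0$. Hence $\dot d/(t\Pi)$ is entire. By \eqref{growth} and \eqref{lower} it is a constant, say $\dot d=c_*t\,\Pi$.

At $t=r_l$ we have $\mathcal I_t(X)=0$, and $X=\Pi(r_l)(e_l-\wp)$ has no zero on $\Sigma_0$. A direct computation then turns \eqref{dot} into
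\[
\frac{2d\dot d}X=\dot QX-\frac12\Big(X\big(\dot X/X\big)'\Big)'.
\]
We take the mean over $\Sigma_0$. By \eqref{half}, $\langle(e_l-\wp)^{-1}\rangle=(e_l-e_h)/A_l$. Using \eqref{dE}, we obtain
\[
2c_*S_l=\pm i\big(e_l\langle\dot Q\rangle-\langle\wp\,\dot Q\rangle\big),\qquad l=1,2,3.
\]
If $c_*\ne0$, then $S_l$ is an affine function of $e_l$. Since $e_3<e_2<e_1$, this contradicts Lemma \ref{signs}. So $c_*=0$.

\medskip
\noindent\emph{Step 2: $\dot Q$ is a complex multiple of $Q'$.} Now \eqref{dot} reads
\begin{equation}\label{dot2}
2\mathcal I_t(Y,\dot X)+\Pi\dot QY^2=0.
\end{equation}
Since $X(\cdot,t_n)=0$, the periodic function $\dot X(\cdot,t_n)$ solves the unperturbed third order equation in \eqref{third}. The solutions of that equation are spanned by products of elements of $V_{t_n}$. As $\operatorname{tr}T>2$, the periodic ones are the multiples of $Y$. But $\mathcal I_{t_n}(Y)\ne0$, so \eqref{dot2} gives $\dot X(\cdot,t_n)=0$.

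It follows as before that $\dot X/\Pi$ is a polynomial in $t$ of degree at most one. Divide \eqref{dot2} by $\Pi$. The coefficients of $t^3$ and $t^2$ show that $\dot X/\Pi=-\dot Q/2$. For each $z\in\Sigma_0$ we then choose $t=\wp(z)-C$, so that $Y=0$, and find $\wp'\dot Q'=\wp''\dot Q$. Hence $\dot Q$ is a multiple of $Q'$ on $\Sigma_0$, and therefore in $\Sigma$.

\medskip
\noindent\emph{Step 3: conclusion.} After subtracting a multiple of $\partial_\theta w$ from $\phi$, we have $\dot Q=icQ'$ with $c$ real. By \eqref{bc}, $\dot Q=i\dot\ka_j'-2\ka_j\dot\ka_j$ on $\Sigma_j$. On the other hand, the expressions \eqref{kappa} satisfy \eqref{bc} on all nearby horizontal lines. Differentiating with respect to $y_j$, we obtain a real periodic function $g_j$ with
\[
iQ'=ig_j'-2\ka_jg_j-2P'(2y_j)\quad\text{on }\Sigma_j.
\]
So $\dot\ka_j-cg_j$ is constant, and $\ka_j(\dot\ka_j-cg_j)=cP'(2y_j)$. As $\ka_j$ is not constant, $\dot\ka_j=cg_j$ and $cP'(2y_j)=0$. By \eqref{range}, one of the $b_j$ is less than $\tau/2$, and for this $j$ we have $P'(2y_j)\ne0$. Thus $c=0$ and $\dot\ka_0=0$. So $\phi$ has zero Cauchy data on $\Sigma_0$, and $\phi=0$. \qed

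\section{Proofs of Theorems \ref{vortex} and \ref{disc}}

\begin{proof}[Proof of Theorem \ref{vortex}]
Let $(q_1,\dots,q_m)$ be a critical point of $f_m$. Define
\[
U=8\pi\sum_{l=1}^mG(e^{iz},q_l)-2(1+\alpha)y,\qquad v=-\tfrac12U_z,\qquad Q=v'+v^2.
\]
The function $v$ is meromorphic, and its poles are the points $z_l$ with $e^{iz_l}=q_l$. The equation $\nabla_{x_l}f_m=0$ says exactly that the gradient of $U+4\log|z-z_l|$ vanishes at $z_l$. So $v=(z-z_l)^{-1}+O(z-z_l)$, and $Q$ is holomorphic. On $\Sigma_j$ we have $v=i\ka_j$ with $\ka_j$ real. Hence \eqref{bc} holds with $\ve_0=\ve_1=0$.

The holomorphic function $\exp\int v$ belongs to $V_0$, and it spans the kernel of both $J_0$ and $J_1$. Since $J_0^2=0$ on $V_0$, we get $M(0)=0$. Also, $\ka_0$ is not constant, because $v$ is not. So Lemma \ref{lame} applies, and analytic continuation of \eqref{kappa} gives
\[
v=\zeta(2iy_0)-\zeta(z)+\zeta(z-2iy_0)\quad\text{in }\Sigma.
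\]
Thus the $z_l$ are the points of $2iy_0+\Gamma$ in $\Sigma$. As $\Sigma$ does not meet $\Gamma$, it cannot contain two horizontal rows of $2iy_0+\Gamma$. Hence the $q_l$ form a regular polygon centred at the origin.

On the regular $m$-gon of radius $e^{-y}$, $0<y<L$, the function $f_m$ equals
\[
m\big(4\pi R_m(y)-2(1+\alpha)y\big),
\]
where $R_m$ is the Robin function of the flat cylinder $\Sigma/\frac{2\pi}m\Z$. We have $R_m\to-\infty$ at both ends. Moreover $R_m''<0$, because the Laplacian of the Robin function is a negative multiple of the Bergman kernel on the diagonal. So there is exactly one critical radius. By symmetry, the polygon with this radius is a critical point of $f_m$.

Finally, the masses of an $m$-bubbling sequence tend to $8\pi m$. By Lemma \ref{radial}, the masses of radial solutions tend to $0$ or $\infty$ as $\la\to0$. So for large $n$, $w_n$ is a rotation of some $w_{k_n,\la^{(n)}}$. By Theorem \ref{main}(iv), $k_n$ is bounded and is eventually equal to $m$.
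\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
Now $\Sigma=\{y>0\}$, and we write $\ka=\ka_0$. A bounded solution is continuous at the origin. By interior estimates, its derivatives in $(\theta,y)$ tend to zero as $y\to\infty$. So $Q\to-(1+\alpha)^2/4$, and $Q+(1+\alpha)^2/4$ has only positive Fourier modes. By \eqref{bc}, this property is equivalent to
\begin{equation}\label{BO}
|D|\ka=\ka^2-b^2,\qquad b^2=\frac{(1+\alpha)^2}4-\frac\la8,
\end{equation}
where $|D|e^{in\theta}=|n|e^{in\theta}$.

Conversely, let $\ka$ be a smooth real periodic solution of \eqref{BO}. Then \eqref{bc} defines a bounded holomorphic function $Q$. By \eqref{darboux}, the Hermitian form
\[
\ve_0^{-1/2}|\psi'-i\ka\psi|^2+\ve_0^{1/2}|\psi|^2
\]
on $V_0$ does not depend on the point of $\Sigma_0$. Let $\psi_1,\psi_2$ be an orthonormal basis. Its Wronskian has modulus one. The function $\rho=|\psi_1|^2+|\psi_2|^2$ is periodic, and on $\Sigma_0$ it satisfies $\rho=\ve_0^{-1/2}$ and $\rho_z=i\ka\rho$. Hence $U=-2\log\rho$ solves the equation in \eqref{U} with the right Cauchy data.

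Since $Q$ converges exponentially as $y\to\infty$, the function $\rho e^{-(1+\alpha)y}$ is bounded above and away from zero. So the corresponding $w$ is a bounded solution in the disc. Thus the solutions of \eqref{G} and of \eqref{BO} are in bijection.

It remains to solve \eqref{BO}. This was done in \cite{AT}; we include a short argument in the spirit of \cite{AT,Al}. Taking means gives $b^2=\langle\ka^2\rangle$, so we may assume $b\ge0$. The constants $\ka=\pm b$ give the radial solutions.

Let $\ka$ be non-constant, and let $F=u+i\tilde u$ be bounded and holomorphic with $u=\ka+b$ on $\Sigma_0$. Then $u_y=(2b-u)u$ on $\Sigma_0$. Hopf's lemma at a minimum point gives $u>0$. By the Cauchy--Riemann equations, the harmonic function
\[
g=u_\theta+u\tilde u=\Re\big(F'-\tfrac i2F^2\big)
\]
satisfies $g_y=(2b-u)g$ on $\Sigma_0$. So $\operatorname{div}(u^2\nabla(g/u))=0$ with the Neumann condition, and $g/u$ is constant. By adding a constant to $\tilde u$ we arrange that $g=0$.

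Then $F'=\frac i2(F^2-k^2)$, where $k=\lim_{y\to\infty}F$ and $k^2$ is real. As $\Re k>0$, we have $k>0$. So $(F-k)/(F+k)=re^{ikz}$, where $k$ is an integer and $0<|r|<1$. This function gives a solution of \eqref{BO} if and only if $2b=k(1+|r|^2)/(1-|r|^2)$. Hence, up to rotations, there is exactly one non-constant solution for each positive integer $k<2b$. This inequality is the same as $\la<2((1+\alpha)^2-k^2)$.
\end{proof}

\section{Appendix}
Here we prove Lemmas \ref{radial}, \ref{signs} and \ref{bounds}.

\begin{proof}[Proof of Lemma \ref{radial}]
The solutions of $U_{yy}+8e^U=0$ are given by $4e^U=p^2\cosh^{-2}(py-\xi_0)$, with $p>0$ and $\xi_0\in\R$. Put $\xi_1=pL-\xi_0$. The boundary conditions are $4\ve_j\cosh^2\xi_j=p^2$. They give
\[
\tanh\xi_0=\frac{\cosh pL-e^\nu}{\sinh pL},\qquad\tanh\xi_1=\frac{\cosh pL-e^{-\nu}}{\sinh pL},
\]
which can be solved exactly when $pL>|\nu|$. Formula \eqref{lap} and the value of the mass follow. The function
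\[
\frac{\la'(p)}{L\la(p)}=\frac{\sinh pL}{\cosh pL-\cosh\nu}-2\Big(\coth pL-\frac1{pL}\Big)
\]
decreases strictly from $+\infty$ to $-1$, and its zero is $p_0$.

In the variable $\xi=py-\xi_0$, the linearized operator is $p^2(-\partial_\xi^2-2\cosh^{-2}\xi)$ on $(-\xi_0,\xi_1)$. It annihilates $\tanh\xi$. By Sturm's theorem the second eigenvalue is positive, and $\mu\le0$ implies $\xi_0,\xi_1>0$. The operator maps $\partial_pw^p$ to $8e^U\la'/\la$, and $\partial_pU\not\equiv0$. Hence $\mu=0$ if and only if $\la'=0$.

As $p\downarrow|1+\alpha|$ we have $e^U\to0$, so $\mu>0$ for $p<p_0$. On the whole line, $-\partial_\xi^2-2\cosh^{-2}\xi$ has the ground state $1/\cosh\xi$, with eigenvalue $-1$. So $\mu>-p^2$. As $p\to\infty$ we have $\xi_j=pL/2+O(1)$, and cutting off the ground state gives $\mu=-p^2(1+O(e^{-pL}))$. Thus $\mu<0$ for $p>p_0$.

In this range $\la'<0$, so the boundary conditions give $\xi_j'>0$. By Hadamard's formula $(\mu/p^2)'<0$, and so $\mu'<0$. Hence for each $k\ge1$ there is exactly one $p_k$ with $\mu(p_k)=-k^2$. It satisfies $p_k>k$ and $p_k=k+o(1)$.

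Finally let $p>k\ge1$. The solutions of the eigenvalue equation at $-k^2$ are spanned by $e^{\pm ky}(k\mp p\tanh\xi)$. A non-trivial one vanishes at both ends if and only if
\[
k^2+p^2\tanh\xi_0\tanh\xi_1=kp\,(\tanh\xi_0+\tanh\xi_1)\coth kL.
\]
Since $1+\tanh\xi_0\tanh\xi_1=(\tanh\xi_0+\tanh\xi_1)\coth pL$, this is \eqref{pk}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{signs}]
By the definition of $\Phi_a$, we have $S_l=r_l(e_l-e_h)/N_l$, where
\[
N_l=Z_l(b_0)+Z_l(b_1),\qquad Z_l(b)=e_lb-i\big(\zeta(\omega_l+ib)-\zeta(\omega_l)\big).
\]
The only exception occurs when some $b_j$ equals $\tau/2$; then $E(\omega_3)=0$ and $S_3=0$. The functions $Z_l$ are real and odd. By \eqref{half},
\[
Z_l'(b)=\frac{A_l}{e_l-P(b)}.
\]
Since $P\le e_3$ and $A_1>0>A_2$, we get $N_1>0>N_2$. Hence $S_1>0>S_2$. To compare $S_3$ with $S_2$ we may assume $b_0\le b_1$ and $b_1\ne\tau/2$.

Suppose that $b_1>\tau/2$. Then $b_0<\tau-b_1<\tau/2$ by \eqref{range}. The function $Z_3$ increases on $(0,\tau/2)$. By \eqref{leg},
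\[
N_3=Z_3(b_0)-Z_3(\tau-b_1)+\tau(e_3-e_v)<0.
\]
So $S_3>0>S_2$.

Suppose that $b_1<\tau/2$. Then $N_3>0$, and comparing $Z_2'$ with $Z_3'$ gives
\[
\frac{|N_2|}{N_3}<\frac{|A_2|}{A_3}=\frac{e_1-e_2}{e_1-e_3}.
\]
On the line $y=\tau/2$, formula \eqref{half} gives
\[
e_2-\wp(z+\omega_1)=(e_1-e_2)\frac{\wp(z)-e_3}{e_1-\wp(z)}\ge\frac{e_1-e_2}{e_1-e_3}\,(\wp(z)-e_3).
\]
Taking means, we obtain $|N_2|/N_3<(e_2-e_h)/(e_h-e_3)$. Since $0<r_3<r_2$, this implies $|S_3|<|S_2|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bounds}]
The maximum principle gives $w>0$. Testing \eqref{G} with the first eigenfunction of $-\Delta$ gives $\la\le c$. We use the notation of Lemma \ref{structure}.

Let $F(s)=e_hs-i\zeta(is)$. By \eqref{kappa}, the mean of $\ka_j$ is $F(2y_j)$ plus a constant which does not depend on $y_j\in(0,\tau)$. By \eqref{leg}, $F(s+\tau)=F(s)-k$. So the mass is
\begin{equation}\label{mass}
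8\pi\big(k+F(\tau-b_0)-F(b_1)\big)=8\pi k+8\pi\int_{b_0}^{\tau-b_1}\big(e_h-P(s)\big)\,ds>8\pi k.
\end{equation}
Below we use that the functions $\wp,\zeta,\sigma$ depend continuously on $\tau\in[2L,\infty]$. Recall also that the $\ve_j$ are bounded and that $\ve_1/\ve_0$ is fixed.

We claim that $b_0$ and $b_1$ stay away from zero. The relations \eqref{range}, \eqref{data} and \eqref{match} are symmetric in the two indices, so suppose that $b_0\to0$ along a sequence. Then $\beta\to0$ and $P(b_1)=P(\beta)+\ve_1\to-\infty$. Since $b_1\to2L$, this forces $\tau\to2L$.

On the interval $(b_0,\tau-b_1)$ we now have $0<P(s)-P(\beta)\le\ve_1$ and $P(s)=-s^{-2}+O(1)$. Hence $s/\beta\to1$ and $P'(s)/P'(\beta)\to1$, uniformly on this interval. By \eqref{Lambda} and \eqref{match},
\[
-2H(\beta)=\int_{b_0}^{\tau-b_1}\frac{P'(\beta)}{P(s)-C}\,ds=(1+o(1))\log\frac{\ve_1}{\ve_0}.
\]
But $H(\beta)\sim-\tau/\beta\to-\infty$. This contradiction proves the claim.

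Since $y_0>b_1/2$ and $\tau-y_1>b_0/2$, the strip stays away from $\Gamma$. Also $C=P(b_0)-\ve_0$ is bounded. So $Q$ is uniformly bounded, and by \eqref{bc} so is $\ka_0$.

Given $z\in\Sigma$, let $\psi\in V_0$ satisfy $\psi(z)=1$ and $\psi'(z)=0$. We evaluate the constant in \eqref{cons} at $z$ and at the point of $\Sigma_0$ below $z$. This gives $\rho(z)^{-1}\le c\la^{-1/2}$, which is the required bound on $w$.

Finally let $\la\to0$. By \eqref{mass}, it suffices to show that $\tau\to2L$. Suppose that $\tau\to\tau_\infty\in(2L,\infty]$ along a sequence. We have $P(b_j)-P(\beta)\to0$ for both $j$, and $b_0+b_1=2L<\tau_\infty$. By the symmetry and monotonicity of $P$, the numbers $b_0,b_1,\beta$ all tend to $L$. But then, for both $j$,
\[
\Lambda(b_j)=\log\Big|\frac{\sigma(ib_j+i\beta)}{\sigma(ib_j-i\beta)}\Big|+O(1)\to+\infty,
\]
which contradicts \eqref{match}.
\end{proof}

\end{document}
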